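\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{runin}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{runin}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1:} }{\ $\blacksquare$\par\medskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\HH}{{\mathfrak H}^1}
\newcommand{\db}{\bar\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\per}{\operatorname{per}}
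\newcommand{\im}{\operatorname{im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf Algebraic dimension in families\\[2mm] of compact complex manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\small
\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract}\\
Consider a smooth family of compact complex manifolds whose first
cohomology is spanned by holomorphic differentials (closed
holomorphic 1-forms) and their conjugates. We prove that no fiber has
smaller algebraic dimension than the very general one. In particular,
the algebraic dimension is upper semicontinuous in every family of
simply connected manifolds. Semicontinuity was known under the
$\partial\db$-lemma, and is known to fail for $b_1=1$. For
one-parameter families of manifolds without holomorphic differentials,
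we show that the algebraic dimension can drop only on a discrete set,
and only at fibers carrying a non-constant automorphic
plurisubharmonic function.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Algebraic dimension and deformations}

The {\bf algebraic dimension} $a(X)$ of a connected compact complex
manifold $X$ is the largest number of algebraically independent
meromorphic functions on $X$. By a {\bf family} we mean a proper
holomorphic submersion $p:\cX\to S$ with connected fibers $X_s$, over
a connected complex manifold $S$. Tori and K3 surfaces show that
$a(X_s)$ can jump up on a dense subset of $S$. The question is whether
it can jump down.

\begin{definition}
The algebraic dimension is {\bf upper semicontinuous} in a family if
$a(X_s)$ takes its minimal value outside a countable union of locally
closed submanifolds of $S$ of positive codimension.
\end{definition}

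When $S$ is a curve, this says that an inequality $a(X_s)\geq k$ which
holds for uncountably many fibers holds for all of them.

The answer is understood when the fibers are close to being K\"ahler.
Semicontinuity holds for families of K\"ahler manifolds (\cite{Fu},
\cite[Section 4]{FP}). Limits of projective and Moishezon manifolds
were treated by Popovici (\cite{P1}, \cite{P2}) and by Rao and Tsai
(\cite{RT}). Barlet (\cite{B1}) proved semicontinuity near a fiber
with a strongly Gauduchon metric. Recently Rao (\cite{R}) proved it
over a disc when all fibers but one satisfy the $\partial\db$-lemma;
compare \cite{B2}. In the opposite direction, Fujiki and Pontecorvo
(\cite{FP}) found a family of class VII surfaces with $a(X_t)=1$ for
$t\neq0$ and $a(X_0)=0$.

The positive results all concern manifolds on which the homology class
of a divisor bounds its volume. Many basic non-K\"ahler manifolds are
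not of this kind. A Calabi--Eckmann manifold, or a compact semisimple
Lie group, contains many divisors, and all of them vanish in real
homology. As far as we know, the question has been open even for
simply connected manifolds.

\subsection{Semicontinuity and holomorphic differentials}

We write $\HH(X)$ for the space of {\bf holomorphic differentials},
that is, of closed holomorphic 1-forms on $X$. Fino, Grantcharov and
Verbitsky (\cite{FGV}) bound the algebraic dimension of a complex
nilmanifold by $\dim\HH$, and point out that compact Lie groups
violate this bound. So in general the differentials do not control the
size of $a(X)$. We show that they do control the way it varies.

\begin{definition}
The {\bf defect} of $X$ is $\delta(X):=b_1(X)-2\dim\HH(X)$.
\end{definition}

The defect is non-negative. It vanishes exactly when the differentials
and their conjugates span $H^1(X,\C)$.

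\begin{theorem}\label{main}
Let $\cX\to S$ be a family such that $\delta(X_s)=0$ for all $s$ in a
non-empty open set. Then the algebraic dimension is upper
semicontinuous in this family.
\end{theorem}

\begin{pf} See Section \ref{proofs}. \end{pf}

\begin{corollary}\label{simply}
The algebraic dimension is upper semicontinuous in every family of
manifolds with $b_1=0$. In particular, this holds for simply connected
manifolds.
\end{corollary}

\begin{remark}
The $\partial\db$-lemma implies $\delta=0$, so Theorem \ref{main}
contains Rao's theorem. The surfaces of Fujiki and Pontecorvo have
$b_1=\delta=1$. Hence both statements above fail if 0 is replaced by 1.
\end{remark}

Theorem \ref{main} comes from a statement about divisors. Let
$\cD\to S$ be the relative Barlet space of non-zero effective divisors
in the fibers.

\begin{theorem}\label{divisors}
Let $\cX\to S$ be a family over a curve, with $\delta(X_s)=0$ for all
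$s$. Then every irreducible closed analytic subset of $\cD$ either
lies over a single point or maps onto $S$.
\end{theorem}

\begin{pf} See Section \ref{proofs}. \end{pf}

At the other extreme, when there are no differentials at all,
semicontinuity can fail. We show that it fails rarely, and for a
specific reason.

\begin{definition}
An {\bf automorphic function} of $X$ is a function $\varphi$ on the
universal cover of $X$ such that every deck transformation changes
$\varphi$ by an additive real constant.
\end{definition}

\begin{theorem}\label{nodiff}
Let $\cX\to S$ be a family over a curve, with $\HH(X_s)=0$ for all
$s$. Then $a(X_s)$ takes one value $k$ outside a countable set, and
$\{s: a(X_s)<k\}$ has no accumulation point in $S$. If $a(X_s)<k$,
then $X_s$ has a non-constant automorphic plurisubharmonic function.
\end{theorem}

\begin{pf} See Section \ref{proofs}. \end{pf}

This covers all one-parameter families with $b_1\leq1$. We do not know
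whether the first assertion holds for arbitrary families.

The proofs have three parts. In Section \ref{volume} we replace the
homology class of a divisor by an additive {\em holomorphic} function
$\ell$ on $\cD$, whose real part is comparable to the volume. It turns
a family of divisors into a multivalued holomorphic function on the
base. A priori this function may have infinitely many branches, and
they may all escape to infinity. In Section \ref{finite} we show that
its values at any one point generate a finitely generated group.
Section \ref{curves} is the core of the paper. There we use finite
generation to build a Galois closure of the function, with group
acting by integer matrices. Poincar\'e series for this group show that
the singularities are isolated, and the Schwarz lemma then removes
them.

Measuring divisors by Gauduchon forms is the method of \cite{P1} and
\cite{B1}. Our Lemma \ref{sector} plays the role of the phase estimate
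of \cite{R}, where the volume is a single-valued function on the base.

\section{The complex volume of a divisor}\label{volume}

Let $n$ be the dimension of the fibers. We assume $n\geq2$, since for
curves there is nothing to prove.

\subsection{The space of divisors}

Volumes are taken with respect to a fixed Hermitian metric on $\cX$.
We use two standard properties of $\cD$ (see \cite{BM}).
\begin{itemize}
\item[(D1)] A closed set of divisors of bounded volume, lying over a
compact subset of $S$, is compact (Bishop's theorem). In particular, a
closed analytic subset of $\cD$ has countably many irreducible
components.
\item[(D2)] An analytic family of divisors over a reduced space
$B\to S$ is the same as an effective Cartier divisor in
$\cX\times_SB$ containing no fiber. Its local equations are the
Weierstrass polynomials of the cycles.
\end{itemize}

\begin{claim}\label{Dk}
For $k\geq1$, the set $\{s:a(X_s)\geq k\}$ is the image of a closed
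analytic subset $\cD_k\subset\cD$.
\end{claim}

\begin{pf}
Let $\cD_k$ consist of the divisors $D$ with
$h^0(\cO(mD))\geq\binom{m+k}{k}$ for all $m\geq1$. It is closed and
analytic by (D2) and Grauert's semicontinuity theorem
(\cite[Ch.~III]{BS}). If $X_s$ has $k$ algebraically independent
meromorphic functions, the sum of their polar divisors lies in
$\cD_k$. The converse follows from the bound
$h^0(\cO(mD))=O(m^{a(X_s)})$ (\cite[Theorem 8.1]{U}).
\end{pf}

\subsection{Holomorphic differentials}

Let $X$ be a compact complex manifold. The real Bott--Chern group
$H^{1,1}_{BC}(X,\R)$ is finite-dimensional and can be computed by
currents. Its linear functionals have the form
$T\mapsto\int T\wedge\Omega$, where $\Omega$ is a real
$(n-1,n-1)$-form with $\partial\db\Omega=0$ (\cite{Sc}). There is
always a Hermitian form $\omega$ with $\partial\db\omega^{n-1}=0$, a
{\bf Gauduchon metric} (\cite{Ga}).

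If $\gamma$ is a closed real 1-form, then $i\partial\gamma^{0,1}$ is a
closed real $(1,1)$-form. This defines a linear map
$j:H^1(X,\R)\to H^{1,1}_{BC}(X,\R)$.

\begin{claim}\label{j}
\begin{itemize}
\item[(i)] The rank of $j$ is $\delta(X)$.
\item[(ii)] A class in $\im j$ contains a non-zero positive current
if and only if $X$ has an automorphic plurisubharmonic function which
is not pluriharmonic.
\item[(iii)] If $\HH(X)=0$, all automorphic pluriharmonic functions
are constant.
\end{itemize}
\end{claim}

\begin{pf}
If $i\partial\gamma^{0,1}=i\partial\db f$ with $f$ real, then
$(\gamma-df)^{1,0}$ is a holomorphic differential. Hence $\ker j$ is
the image of $\Re:\HH(X)\to H^1(X,\R)$. The latter map is injective,
because pluriharmonic functions on $X$ are constant. This gives (i).

Let $\varphi_\gamma$ be a primitive of $\gamma$ on the universal
cover. The automorphic functions are the sums $\varphi_\gamma+f$ with
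$f$ a function on $X$, and the currents in $j(\gamma)$ are the
$i\partial\db(\varphi_\gamma+f)$. This gives (ii). Finally, if
$\varphi$ is automorphic and pluriharmonic, then
$\partial\varphi\in\HH(X)$.
\end{pf}

For the rest of this section the base is a disc $\Delta$ with
coordinate $t$. We fix a smooth trivialization
$\cX\cong M\times\Delta$, and regard forms on $M$ as forms on $\cX$
and on each fiber.

Put $K=K_{\cX/\Delta}$ and $\mathcal F=R^{n-1}p_*K$. A germ of
$\mathcal F$ is represented by a $\db$-closed $K$-valued
$(0,n-1)$-form $\beta$. Its restriction $\beta_t$ to $X_t$ is a
$d$-closed form of type $(n,n-1)$. Integration along the fibers maps
$K$-valued $(0,n+q)$-forms to $(0,q)$-forms on the base. It commutes
with base change and, up to sign, with $\db$. We therefore have a
morphism of sheaves
\[
\per:\mathcal F\to\cO_\Delta\otimes H^1(M,\C)^*,\qquad
\per(\beta)(t)(\gamma)=\int_{X_t}\gamma\wedge\beta_t .
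\]

\begin{lemma}\label{periods}
For every $t$, the restriction $\mathcal F_t\to H^{n-1}(X_t,K_{X_t})$
is surjective, and the image of $\per$ at $t$ is the annihilator of
$\HH(X_t)$. Consequently, $\delta(X_t)$ takes its maximal value
outside a discrete set.
\end{lemma}

\begin{pf}
Since $h^n(X_t,K_{X_t})=1$ for all $t$, the sheaf $R^np_*K$ is locally
free. Multiplication by a local parameter is thus injective on it, and
the long exact sequence gives the surjectivity. The sequence
$0\to\C\to\cO\to d\cO\to0$ identifies $\HH(X_t)$ with the kernel of
$H^1(X_t,\C)\to H^1(X_t,\cO)$. Serre duality now gives the image of
$\per$. The rank of $\per$ is maximal outside a discrete set.
\end{pf}

\subsection{Construction of the complex volume}

We work under one of the following two assumptions, each of which
comes with a subgroup $\Pi\subset i\R$.
\begin{itemize}
\item[(A)] The dimension of $\HH(X_t)$ is constant, and all
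automorphic plurisubharmonic functions of $X_0$ are pluriharmonic. We
put $\Pi=0$.
\item[(B)] $\HH(X_t)=0$ for all $t$. We put $\Pi=2\pi i\Z$.
\end{itemize}
By Claim \ref{j}, assumption (A) holds if $\delta(X_t)=0$ for all $t$.

\begin{proposition}\label{ell}
Assume (A) or (B). After shrinking $\Delta$, there exist a function
$\ell:\cD\to\C/\Pi$ and a constant $C>0$ such that
\begin{itemize}
\item[(i)] $\ell(D+D')=\ell(D)+\ell(D')$ for divisors in the same fiber;
\item[(ii)] $\ell$ is holomorphic along every holomorphic map from a
manifold to $\cD$;
\item[(iii)] $\Re\ell(D)\geq C^{-1}\vol D$, and in case (A) also
$|\ell(D)|\leq C\vol D$.
\end{itemize}
\end{proposition}

\begin{pf}
{\bf Step 1: a form on $X_0$.} Fix a Gauduchon metric $\omega$ on
$X_0$. Let $P\subset H^{1,1}_{BC}(X_0,\R)$ be the set of classes of
closed positive currents $T$ with $\int T\wedge\omega^{n-1}=1$. It is
compact and convex, and the functionals positive on $P$ form a
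non-empty open cone. Given such a functional $\Omega$, put
\[
\beta_0=\frac i\pi\,\partial\Omega,\qquad
h(\gamma)=\int_{X_0}\gamma\wedge\beta_0
=\frac1\pi\int_{X_0}j(\gamma)\wedge\Omega .
\]
Then $\beta_0$ is a closed $(n,n-1)$-form, and $h$ is real on
$H^1(M,\R)$.

In case (A), $P$ is disjoint from $\im j$ by Claim \ref{j}, and we
choose $\Omega$ with $h=0$. In case (B), $j$ is injective. So we can
choose $\Omega$ with $h$ rational, and rescale it to make $h$ integral
on $H^1(M,\Z)$. In both cases
\begin{equation}\label{int}
2\pi i\,h(H^1(M,\Z))\subset\Pi .
\end{equation}

{\bf Step 2: extension with constant periods.} By Lemma
\ref{periods}, the class of $\beta_0$ extends to a germ $\beta'$ of
$\mathcal F$. The morphism $\per$ has constant rank, so its image is a
subbundle. This subbundle contains the constant section $h$: in case
(A) because $h=0$, and in case (B) because $\per$ is surjective. The
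section $\per(\beta')-h$ vanishes at $0$, so it equals
$t\per(\beta'')$ for some germ $\beta''$. Put $\beta=\beta'-t\beta''$.
After adding a $\db$-exact form, we may assume that $\beta$ restricts
to the form $\beta_0$ on $X_0$. After shrinking $\Delta$,
\begin{equation}\label{const}
\int_{X_t}\gamma\wedge\beta_t=h(\gamma)\qquad
\text{for all }t\in\Delta,\ \gamma\in H^1(M,\C).
\end{equation}

{\bf Step 3: definition of $\ell$.} Let $e\geq1$ annihilate the
torsion of $H^2(M,\Z)$. Choose a basis of the free group $eH^2(M,\Z)$,
and realize its elements by Hermitian line bundles on $M$ with unitary
connections. Tensor products give such a bundle $(L_c,\nabla_c)$ for
each $c\in eH^2(M,\Z)$. Its curvature $F_c$ is additive in $c$. Put
$\theta_c=\frac i{2\pi}F_c$.

Let $D\subset X_t$ be a divisor and $c=c_1(\cO(eD))$. A smooth
isomorphism $\cO(eD)\cong L_c$ turns the $\db$-operator into
$\nabla_c^{0,1}+\phi$, where $\phi$ is a $(0,1)$-form. Another
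isomorphism changes $\phi$ by $(g^{-1}dg)^{0,1}$ for some
$g:M\to\C^*$. By \eqref{int} and \eqref{const}, the integral
$\int_{X_t}\phi\wedge\beta_t$ is therefore well defined modulo $\Pi$.
It is additive in $D$.

Now let $D$ vary holomorphically over a polydisc $B$. By (D2), we can
choose $\phi$ on the whole of $\cX\times_\Delta B$, and there
$\db\phi=-F_c^{0,2}$. Hence $\db$ of the function
$\int_{X_t}\phi\wedge\beta_t$ on $B$ is the pullback of a $(0,1)$-form
$\alpha_c$ on $\Delta$. Up to sign, $\alpha_c$ is the fiber integral of
$F_c^{0,2}\wedge\beta$, so it depends only on $c$, and additively.
Choose smooth functions $\kappa_c$ on $\Delta$, additive in $c$, with
$\db\kappa_c=-\alpha_c$ and $\kappa_c(0)=\int_M\theta_c\wedge\Omega$.
Then
\[
\ell(D):=\kappa_c(t)+\int_{X_t}\phi\wedge\beta_t
\]
satisfies (i) and (ii).

{\bf Step 4: estimates.} Put $v=\vol D$. All constants below are
uniform in $D$ and in $t$ near $0$. Integrating closed forms of $M$
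over $D$ gives $\|c\|=O(v)$.

The Chern connection of $\cO(eD)$ is $\nabla_c+\phi-\bar\phi$. If
$\sigma$ is the canonical section, the Poincar\'e--Lelong formula reads
\[
e[D]-\theta_c=d\eta,\qquad
\eta=\frac i{2\pi}\big(\phi-\bar\phi+(\db-\partial)\log|\sigma|\big).
\]
Since $\beta_t$ is closed and of type $(n,n-1)$, we have
$\int\phi\wedge\beta_t=-2\pi i\int\eta\wedge\beta_t$.

The Green operator $\mathbb G$ of a fixed Riemannian metric on $M$
gives a second real primitive $\eta'=d^*\mathbb G(e[D]-\theta_c)$. It
satisfies $|\int\eta'\wedge\psi|=O(v)\|\psi\|_{C^1}$ for all test
forms $\psi$. By \eqref{const}, the number
$\int(\eta-\eta')\wedge\beta_t$ is real, and it is zero in case (A).
Thus $|\ell(D)|=O(v)$ in case (A). In both cases, using
$\beta_t=\beta_0+O(|t|)$ in $C^1$, we get
\begin{align*}
\Re\ell(D)&=\kappa_c(0)+2\pi\Im\int_M\eta'\wedge\beta_0+O(|t|v)\\
&=\int_M\theta_c\wedge\Omega+\int_M\eta'\wedge d\Omega+O(|t|v)
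=e\int_D\Omega+O(|t|v).
\end{align*}

It remains to bound $v^{-1}\int_D\Omega$ below by a positive constant
for small $t$. If this were impossible, a sequence of currents
$v^{-1}[D]$ with $t\to0$ would converge weakly on $M$ to a non-zero
closed positive $(1,1)$-current $T$ of $X_0$ with
$\int T\wedge\Omega\leq0$. This contradicts the positivity of $\Omega$
on $P$.
\end{pf}

\section{Divisors on a single manifold}\label{finite}

In this section $X$ is any connected compact complex manifold. We fix
an algebraic reduction (\cite{U}). It consists of a modification
$\mu:X'\to X$ with $X'$ smooth, and a holomorphic surjection
$f:X'\to Y$ with connected fibers onto a projective manifold, such
that all meromorphic functions on $X'$ come from $Y$.

The next lemma is due to Fischer and Forster (\cite{FF}, see also
\cite{Ca}). We include a short proof, in the manner of Jouanolou
(\cite{J}).

\begin{lemma}\label{horizontal}
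Only finitely many prime divisors of $X'$ map onto $Y$.
\end{lemma}

\begin{pf}
Suppose that $D_1,\dots,D_N$ do, with $N>n+\dim H^1(X',\Omega^1)$. The
obstruction to finding a meromorphic 1-form with logarithmic poles and
constant residues $c_i$ along $D_i$ lies in $H^1(X',\Omega^1)$. So
there are such forms $\omega_0,\dots,\omega_n$ whose residue vectors
$c^0,\dots,c^n\in\C^N$ are linearly independent. By Cramer's rule,
they satisfy a non-trivial relation $\sum_k (f^*\psi_k)\,\omega_k=0$
with $\psi_k$ meromorphic on $Y$. Take the residue along $D_i$. Since
$D_i$ maps onto $Y$, we obtain $\sum_kc^k_i\psi_k=0$ for each $i$.
Hence all $\psi_k$ vanish, a contradiction.
\end{pf}

\begin{proposition}\label{fg}
Let $\ell$ be a homomorphism from the group of divisors of $X$ to an
abelian group. Assume that $\ell$ is constant on every family of
effective divisors parametrized by a compact connected Riemann
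surface. Then the image of $\ell$ is finitely generated. Moreover, the
number of values of $\ell$ on effective divisors of volume at most $d$
is bounded by a polynomial in $d$.
\end{proposition}

\begin{pf}
Let $Y^\circ\subset Y$ be the set of regular values of $f$. Let
$F_1,\dots,F_r$ be the prime divisors of $X'$ which map onto $Y$ or
into $Y\setminus Y^\circ$. They are finite in number by Lemma
\ref{horizontal}. Any other prime divisor is the closure of
$f^{-1}(H\cap Y^\circ)$ for a prime divisor $H\subset Y$ meeting
$Y^\circ$. It differs from $f^*H$ by divisors $F_i$ whose images have
codimension at least 2. So for an effective divisor $D\subset X$,
\begin{equation}\label{decomp}
\mu^*D=f^*H+\sum_in_iF_i ,
\end{equation}
where $H$ is effective, and $n_i\geq0$ unless
$\operatorname{codim}f(F_i)\geq2$.

The operation $\mu_*f^*$ takes families of effective divisors over a
smooth curve to such families. Hence $\ell(\mu_*f^*H)$ depends only on
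the algebraic equivalence class of $H$, that is, on its class in the
finitely generated group $NS(Y)$. Since
$\ell(D)=\ell(\mu_*f^*H)+\sum n_i\ell(\mu_*F_i)$, the image of $\ell$
is finitely generated.

Now let $\vol D\leq d$. It suffices to show that $\deg H=O(d)$ and
$n_i=O(d)$, because effective divisors of degree $O(d)$ represent only
polynomially many classes in $NS(Y)$. The Bott--Chern class of $D$ has
norm $O(d)$. So for any fixed holomorphic map from a compact Gauduchon
manifold to $X$, the pullback of $\cO(D)$ has degree $O(d)$.

Suppose $\dim Y\geq1$; otherwise $H=0$. Let $\Gamma\subset Y$ be a
general curve section in a projective embedding. It meets $Y^\circ$
and misses those $f(F_i)$ which have codimension at least 2. Let $V$
be a resolution of the component of $f^{-1}(\Gamma)$ which maps onto
$\Gamma$. This component lies in no $F_i$. Fix a Gauduchon metric on
$V$, and restrict \eqref{decomp} to $V$. The terms $n_iF_i$ contribute
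non-negative degrees. The term $f^*H$ contributes $H\cdot\Gamma$ times
the positive volume of a fiber of $V\to\Gamma$. Therefore
$\deg H=H\cdot\Gamma=O(d)$.

It follows that both effective divisors $\mu^*D$ and $f^*H$ have
volume $O(d)$ in $X'$. Their multiplicities along $F_i$ are then
$O(d)$, and so is $n_i$.
\end{pf}

\section{Curves with finitely generated fibers}\label{curves}

This section belongs to function theory in one variable. Let $\Pi$ be
$0$ or $2\pi i\Z$, and put $A=\C/\Pi$. We use coordinates $(t,w)$ on
$\Delta\times A$. A subset of $\Delta$ is called {\bf discrete} if it
has no accumulation point in $\Delta$.

\begin{theorem}\label{abstract}
Let $R\subset\Delta\times A$ be a closed irreducible analytic curve on
which $t$ is non-constant. Assume that
\begin{itemize}
\item[(i)] $\Re w>0$ on $R$, and if $\Pi=0$, then $|w|/\Re w$ is
bounded on $R$;
\item[(ii)] each fiber $R_t\subset A$ generates a finitely generated
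group;
\item[(iii)] for each $t$, the number of $w\in R_t$ with $\Re w\leq d$
is bounded by a polynomial in $d$.
\end{itemize}
Then $\Delta\setminus t(R)$ is discrete. If $\Pi=0$, it is empty.
\end{theorem}

Note that by (i), the map $(t,\Re w):R\to\Delta\times\R$ is proper. We
use standard facts on polar sets, for which see \cite{Ra}.

\subsection{The Galois closure}

The branches of $R$ need not continue along every path in $\Delta$.
The following lemma, a form of the classical Iversen property, is our
substitute for continuation.

\begin{lemma}\label{polar}
Let $q:C\to C'$ be a non-constant holomorphic map of connected Riemann
surfaces. Suppose that $C$ carries a positive harmonic function $u$
such that $(q,u):C\to C'\times\R$ is proper. Then $C'\setminus q(C)$
is closed and polar.
\end{lemma}

\begin{pf}
Put $\rho(y)=\inf\{u(x):q(x)=y\}\in(0,+\infty]$. By properness, $\rho$
is lower semicontinuous, and the infimum is attained for $y\in q(C)$.
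Let it be attained at $x$. The average of $u$ over the local sheets of
$q$ at $x$ is harmonic near $y$, is at least $\rho$, and equals $\rho$
at $y$. Hence $\rho$ is superharmonic. The complement of the open set
$q(C)$ is the set where $\rho=+\infty$.
\end{pf}

For $m\geq1$, consider the fiber power
\[
R^{(m)}=\{(t,w_1,\dots,w_m): w_i\in R_t\}\subset\Delta\times A^m ,
\]
and put $R^{(0)}=\Delta$. Locally $R^{(m)}$ is a finite union of finite
images of curves $\{\xi_1^{k_1}=\dots=\xi_m^{k_m}\}$. So it has pure
dimension 1, and $t$ is non-constant on each component. Let
$\mathcal S$ be the countable set of normalizations of the irreducible
components of all the $R^{(m)}$. Forgetting some of the coordinates
$w_i$ gives {\bf projections} $C\to C'$ between members of
$\mathcal S$. Lemma \ref{polar} applies to them, with $u=\sum\Re w_i$.

Choose a point $t_0\in\Delta$ with the following properties.
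\begin{itemize}
\item[(G1)] $R$ is smooth and unramified over $t_0$.
\item[(G2)] For each projection $C\to C'$, all points of $C'$ over
$t_0$ lie in the image.
\item[(G3)] For each $C\in\mathcal S$ and all integers $n_i$, the
function $\sum n_iw_i:C\to A$ either vanishes identically or has no
zero over $t_0$.
\end{itemize}
These conditions exclude a countable union of polar sets, so $t_0$
exists.

By (G2), $R_{t_0}$ is non-empty. By (ii), finitely many elements
$w_1^0,\dots,w_m^0\in R_{t_0}$ generate the same group as $R_{t_0}$.
Let $\hat R\in\mathcal S$ be the component through
$x_0=(t_0,w_1^0,\dots,w_m^0)$, and write
$\mathbf w=(w_1,\dots,w_m):\hat R\to A^m$. Put
\[
U=t(\hat R),\qquad E=\Delta\setminus U .
\]
The set $E$ is closed and polar, and it contains
$\Delta\setminus t(R)$. Let $G$ be the group of automorphisms of
$\hat R$ over $\Delta$.

\begin{proposition}\label{galois}
Every irreducible component of $\hat R\times_\Delta\hat R$ is the
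graph of an element $g\in G$. For each $g\in G$ there is an integer
matrix $N$ with $\mathbf w\circ g=N\mathbf w$.
\end{proposition}

\begin{pf}
The normalization $C$ of a component belongs to $\mathcal S$. Denote
its coordinates by $(t,\mathbf w,\mathbf w')$. By (G2), some point of
$C$ lies over $x_0$ under the first projection $C\to\hat R$. At this
point the entries of $\mathbf w'$ belong to $R_{t_0}$, so
$\mathbf w'=N\mathbf w$ for an integer matrix $N$. By (G3), this
identity holds on all of $C$. Hence the first projection is proper and
generically injective, so it is an isomorphism. By symmetry, the
second projection is an isomorphism too. Finally, the graph of any
$g\in G$ is a component.
\end{pf}

Thus the fibers of $t:\hat R\to U$ are the orbits of $G$. The group
acts freely at unramified points. Near a point where $t$ has the form
$\xi^k$, each rotation $\xi\mapsto\zeta\xi$ with $\zeta^k=1$ extends to
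an element of $G$ of finite order. So the branch values are isolated
in $U$, and $\hat R\to U$ is a Galois covering away from them.
Invariant holomorphic functions on $\hat R$, and invariant continuous
subharmonic functions, descend to $U$.

\subsection{Poincar\'e series}

For $\lambda\in\R_{>0}^m$, put
\[
\Psi_\lambda=\sum_{g\in G}\exp\big(-\lambda\cdot\Re\mathbf w\circ g\big).
\]

\begin{lemma}\label{series}
This series converges locally uniformly on $\hat R$. Its sum, regarded
as a function on $U$, tends to $0$ at every point of $E$.
\end{lemma}

\begin{pf}
The points $\mathbf w(gx_0)$ are distinct elements of $(R_{t_0})^m$.
By (iii), the series converges at $x_0$ for every $\lambda$. The
functions $\lambda\cdot\Re\mathbf w\circ g$ are positive and harmonic.
By Harnack's inequality, on any compact set the series is dominated
termwise by $\Psi_{\varepsilon\lambda}(x_0)$ for some $\varepsilon>0$.

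Let $\rho(t)$ be the minimum of $\lambda\cdot\Re\mathbf w$ on the fiber
over $t$. By properness, $\rho$ tends to $+\infty$ at every point of
$E$. For $\varepsilon>0$, the function
\[
\Psi_\lambda^\varepsilon=\sum_{g\in G}
\max\big(\exp(-\lambda\cdot\Re\mathbf w\circ g)-\varepsilon,\ 0\big)
\]
is subharmonic on $U$ and vanishes near $E$. Extended by zero, it is
subharmonic on $\Delta$.

Since $E$ is polar, each point of $E$ is the center of a small disc
$V$ with $\partial V\subset U$. By the maximum principle,
$\Psi_\lambda^\varepsilon\leq\max_{\partial V}\Psi_\lambda$ on $V$.
Letting $\varepsilon\to0$, we see that $\Psi_\lambda$ is bounded on
$V\cap U$, for every $\lambda$. The inequality
$\Psi_\lambda\leq e^{-\rho/2}\Psi_{\lambda/2}$ finishes the proof.
\end{pf}

A holomorphic function on $U$ which tends to $0$ at $E$ extends
holomorphically to $\Delta$, by Rad\'o's theorem.

\begin{lemma}\label{discrete}
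The set $E$ is discrete. If $\Pi=0$, the set of branch values of
$\hat R\to U$ is also discrete in $\Delta$.
\end{lemma}

\begin{pf}
Put $z=\exp(-\sum w_i)$, a holomorphic function on $\hat R$. By Lemma
\ref{series}, for each integer $k\geq1$ the sum $\sum_g(z\circ g)^k$
is a holomorphic function on $\Delta$ which vanishes on $E$. These
sums cannot all vanish at $t_0$. Otherwise the entire function
$\zeta\mapsto\prod_g(1-z(gx_0)\zeta)$, which has zeros, would be
identically 1. So $E$ is discrete.

Now let $\Pi=0$. By Proposition \ref{galois}, $G$ acts on the free
abelian group of functions $\sum\Z w_i$. The action is faithful,
because $(t,\mathbf w)$ is generically injective on $\hat R$. By
Minkowski's lemma, the elements which act trivially modulo 3 form a
torsion-free normal subgroup $G'$ of finite index. If $G'=G$, there
are no branch values, so assume $G'\neq G$.

Choose $\lambda\in\R^m_{>0}$ such that $u=\lambda\cdot\mathbf w$ takes
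distinct values at the countably many points $gx_0$. For a coset
$\sigma\neq G'$ and $s>0$, consider the $G'$-invariant function
\[
Q_\sigma=\sum_{g\in G'}e^{-s\,u\circ g}-\sum_{g\in\sigma}e^{-s\,u\circ g}.
\]
We can choose $s=s_\sigma$ with $Q_\sigma(x_0)\neq0$. Indeed, let
$\rho$ be the smallest real part of the exponents $u(gx_0)$ which
occur. As $s\to\infty$, the quantity $e^{s\rho}Q_\sigma(x_0)$ differs
by $o(1)$ from a non-zero finite sum of distinct characters of $s$,
and such a sum does not tend to $0$.

The product of all translates $Q_\sigma\circ g$, over $\sigma\neq G'$
and $g\in G/G'$, is $G$-invariant and not identically zero. By Lemma
\ref{series}, it defines a holomorphic function $Q$ on $\Delta$. A
ramification point $x$ is fixed by some $g\neq1$ of finite order. Then
$\sigma=G'g\neq G'$ and $Q_\sigma(x)=0$. Hence all branch values are
zeros of $Q$.
\end{pf}

\subsection{Removing the punctures}

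Let $T$ denote the shift $(Tf)(\tau)=f(\tau+2\pi i)$.

\begin{lemma}\label{sector}
Let $f$ be a holomorphic function on the half-plane $\Re\tau>0$, with
values in a sector $|\arg f|<\nu\pi/2$, where $\nu<1$. Suppose that
$\chi(T)f=0$ for a non-zero polynomial $\chi$. Then $f$ is bounded on
$[1,\infty)$.
\end{lemma}

\begin{pf}
The function $f^{1/\nu}$ maps the half-plane to itself. The
Schwarz--Pick lemma gives $|f'/f|\leq\nu/\Re\tau$. Therefore
$Tf/f\to1$ uniformly as $\Re\tau\to\infty$, and
$f=O((\Re\tau)^\nu)$ on every horizontal half-strip in
$\Re\tau\geq1$.

Write $\chi=(T-1)^k\chi_1$ with $\chi_1(1)\neq0$, and put
$f_1=\chi_1(T)f$. Then $f_1=(\chi_1(1)+o(1))f$ as $\Re\tau\to\infty$,
so it suffices to bound $f_1$. Since $(T-1)^kf_1=0$, we have
\[
f_1(\tau)=\sum_{r<k}\tau^r\,a_r(e^{-\tau}),
\]
with $a_r$ holomorphic on the punctured unit disc. Now
$(T-1)^{k-1}f_1$ is a non-zero multiple of $a_{k-1}(e^{-\tau})$. By
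descending induction on $r$, each $a_r(e^{-\tau})$ grows at most
polynomially in $\Re\tau$. Hence each $a_r$ is holomorphic at $0$, and
$f_1(\tau)=\sum a_r(0)\tau^r+o(1)$ on the real axis. As
$f_1=O(\tau^\nu)$ with $\nu<1$, this polynomial is constant.
\end{pf}

\begin{pf}[Proof of Theorem \ref{abstract}]
By Lemma \ref{discrete}, $E$ is discrete. Let $\Pi=0$, and suppose
that $t_1\in E$. By the same lemma, $\hat R$ is an unramified Galois
covering over a punctured disc $0<|t-t_1|<\varepsilon$. Lift the map
$\tau\mapsto t_1+\varepsilon e^{-\tau}$ to a map $x(\tau)$ from the
half-plane to $\hat R$. Then $x(\tau+2\pi i)=g\,x(\tau)$ for some
$g\in G$.

Let $N$ be the matrix of $g$ given by Proposition \ref{galois}, and
$\chi$ its characteristic polynomial. Each function $w_i(x(\tau))$ is
annihilated by $\chi(T)$, and by (i) it takes values in a sector as in
Lemma \ref{sector}. So $\mathbf w(x(\tau))$ stays bounded as
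$\tau\to+\infty$. By properness, $x(\tau)$ accumulates at a point of
$\hat R$ over $t_1$. This contradicts $t_1\in E$.
\end{pf}

\section{Proofs of the main results}\label{proofs}

\begin{proposition}\label{local}
Let $\cX\to\Delta$ satisfy (A) or (B), and shrink $\Delta$ as in
Proposition \ref{ell}. Let $Z\subset\cD$ be an irreducible closed
analytic subset on which $t$ is non-constant. Then
$\Delta\setminus t(Z)$ is discrete, and in case (A) it is empty.
\end{proposition}

\begin{pf}
Let $\tilde Z\to Z$ be a resolution. By Proposition \ref{ell} and
(D1), the map $(t,\ell):\tilde Z\to\Delta\times\C/\Pi$ is holomorphic
and proper. By Remmert's theorem, its image $R$ is an irreducible
closed analytic subset.

On each fiber $X_t$, the function $\ell$ extends to a homomorphism on
all divisors. It is constant on families over compact connected
Riemann surfaces, since $\C/\Pi$ is $\C$ or $\C^*$. So Proposition
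\ref{fg} applies. In particular, the fibers $R_t$ are countable, and
$R$ is a curve. Propositions \ref{ell} and \ref{fg} give conditions
(i)--(iii) of Theorem \ref{abstract}. It remains to note that
$t(R)=t(Z)$.
\end{pf}

\begin{pf}[Proof of Theorems \ref{divisors} and \ref{nodiff}]
Let $Z\subset\cD$ be irreducible, closed and analytic, and not
contained in a fiber. Let $W\subset S$ be its image. Take a point $s$
in the closure of $W$, and a small disc centered at $s$. Apply
Proposition \ref{local} to an irreducible component of the part of $Z$
over this disc. Assumption (A) holds in Theorem \ref{divisors}, and
(B) holds in Theorem \ref{nodiff}. We find that $W$ contains a
punctured neighborhood of $s$, and that $s\in W$ whenever (A) holds at
$s$. Since $S$ is connected, $S\setminus W$ has no accumulation point,
and (A) fails at each of its points. This proves Theorem
\ref{divisors}.

For Theorem \ref{nodiff}, let $k$ be the largest integer such that
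$a(X_s)\geq k$ for uncountably many $s$. We may assume $k\geq1$. By
Claim \ref{Dk} and (D1), some irreducible component $Z$ of $\cD_k$ is
not contained in a fiber. The set where $a(X_s)<k$ lies in
$S\setminus W$. At its points (A) fails, which gives the required
plurisubharmonic function.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
Suppose that a set $W\subset S$ has non-empty interior, and contains
every holomorphic disc which it meets in an uncountable set. Then
$W=S$. Indeed, if a coordinate ball meets the interior of $W$, it is
covered by complex lines through a point of that interior, so it lies
in $W$.

Apply this first to $W=\{s:\delta(X_s)=0\}$. The condition on discs
holds by Lemma \ref{periods}, since $\delta\geq0$. Thus all fibers
have defect zero.

Next let $k=1+\min_sa(X_s)$ and $W=\{s:a(X_s)\geq k\}$. The condition
on discs holds by Claim \ref{Dk}, (D1) and Theorem \ref{divisors}.
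Since $W\neq S$, the interior of $W$ is empty. On the other hand, $W$
is the image of $\cD_k$. Stratifying $\cD_k$ by smoothness and by the
rank of the projection, we see that $W$ is a countable union of
locally closed submanifolds. None of them is open.
\end{pf}

The proof also shows that the generic algebraic dimension is realized
by a line bundle on the total space.

\begin{corollary}
Let $\cX\to S$ be as in Theorem \ref{divisors}, and let
$k=\min_sa(X_s)$. Each point of $S$ has a neighborhood $V$, and a line
bundle $L$ on $p^{-1}(V)$, such that $L|_{X_s}$ has Iitaka dimension
at least $k$ for all $s\in V$.
\end{corollary}

\begin{pf}
We may assume $k\geq1$. By Theorem \ref{divisors}, some component of
$\cD_k$ maps onto $S$. So there is a holomorphic disc $B\to\cD_k$
which is finite over a neighborhood $V$ of the given point. Push the
corresponding divisor forward from $\cX\times_SB$ to $p^{-1}(V)$. Its
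restriction to each fiber is an element of $\cD_k$ plus an effective
divisor.
\end{pf}

\section{Examples}

\subsection{Products of spheres and compact Lie groups}

Suppose that $b_1(X)=b_2(X)=0$ and $a(X)>0$. Then $X$ contains a
divisor which is trivial in real homology. So $X$ has no strongly
Gauduchon metric, and it violates the $\partial\db$-lemma. The earlier
semicontinuity theorems do not apply to families of such manifolds,
but Corollary \ref{simply} does.

\begin{example}
A Calabi--Eckmann manifold $S^{2k+1}\times S^{2l+1}$, with $k,l\geq1$,
is an elliptic bundle over $\C P^k\times\C P^l$ (\cite{CE}). Suppose
that uncountably many fibers of a one-parameter family are of this
kind. Then {\em every} fiber has algebraic dimension exactly $k+l$:
Corollary \ref{simply} gives the lower bound, and no fiber is
Moishezon because $b_2=0$.

In the same way, let $G$ be a compact semisimple Lie group with a
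complex structure of Samelson (\cite{Sa}), and let $T$ be a maximal
torus. Every smooth limit of such manifolds has algebraic dimension at
least $\dim_\C G/T$.
\end{example}

\begin{example}
The branching studied in Section \ref{curves} does occur. Let $\C$ act
on $(\C^2\setminus0)\times(\C^2\setminus0)$ by
$s\cdot(x,y)=(e^{sA_t}x,e^{is}y)$, where
\[
A_t=\begin{pmatrix}1&\varepsilon\\ \varepsilon t&1\end{pmatrix},
\qquad |t|<1,
\]
and $\varepsilon>0$ is small. The quotients form a family of complex
structures on $S^3\times S^3$ (\cite{LN}). The eigenlines
$x_2=\pm\sqrt t\,x_1$ give two divisors, which are exchanged by the
monodromy around $0$. Their line bundles come from the characters
$e^{s(1\mp\varepsilon\sqrt t)}$. For $t\neq0$ these bundles are not
isomorphic, because a nowhere vanishing eigenfunction extends to a
nowhere vanishing function on $\C^4$, and so has trivial character.
\end{example}

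\subsection{Sharpness}

\begin{example}
The surfaces of Fujiki and Pontecorvo have $b_1=1$, and hence no
holomorphic differentials. Theorem \ref{nodiff} applies to their
family, and its exceptional set is not empty. In Theorem
\ref{abstract}, the simplest curve with this behavior is
$\{t=e^{-w}\}\subset\Delta\times\C/2\pi i\Z$.
\end{example}

\begin{example}
Finite generation cannot be omitted from Theorem \ref{abstract}. Over
the disc $|t|<1/e$, consider the curve
\[
R=\{(e^{-w^2},w):\ \Re w>0,\ \Re w^2>1\}.
\]
It is closed and irreducible, it lies in the sector $|\arg w|<\pi/4$,
and its fibers have quadratic growth. Yet it has no point over $t=0$.
So the volume estimates of Section \ref{volume} do not suffice on
their own, and the structure of the algebraic reduction has to be
used.
\end{example}

\end{document}
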